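\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\bF}{\mathbb F}\nc{\bC}{\mathbb C}\nc{\bA}{\mathbb A}\nc{\bP}{\mathbb P}
\nc{\Ql}{\overline{\mathbb Q}_\ell}
\nc{\cO}{\mathcal O}\nc{\cC}{\mathcal C}\nc{\cV}{\mathcal V}\nc{\cB}{\mathcal B}
\nc{\cK}{\mathcal K}\nc{\cL}{\mathcal L}\nc{\cT}{\mathcal T}\nc{\cZ}{\mathcal Z}
\nc{\Gr}{\mathrm{Gr}}\nc{\GL}{\mathrm{GL}}\nc{\SL}{\mathrm{SL}}
\nc{\ad}{\mathrm{ad}}\nc{\Ad}{\mathrm{Ad}}\nc{\Hom}{\mathrm{Hom}}
\nc{\Temp}{\mathrm{Temp}}\nc{\vol}{\mathrm{vol}}\nc{\tr}{\on{tr}}
\nc{\bG}{\mathbf G}\nc{\bN}{\mathbf N}\nc{\one}{\mathbf 1}
\nc{\ca}{\check\alpha}

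\begin{document}
\title{Kloosterman identities on loop symmetric spaces and quadratic base change}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the Jacquet--Ye fundamental lemma for all unramified reductive groups, over every local field of positive characteristic and over $p$-adic fields with $p$ large. The proof rests on a smallness property of a map from the open zastava space to a vector bundle. We use the fundamental lemma to describe the generic spectrum of Galois symmetric spaces over local function fields in terms of quadratic base change. The extension may be ramified, as it is for twisted loop symmetric spaces. We deduce a form of Prasad's multiplicity formula for generic representations of arbitrary depth.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a quasi-split connected reductive group over a non-archimedean local field $F$, and let $E/F$ be a separable quadratic extension. Let $\iota$ be the Gelfand--Kazhdan anti-involution of $G$, put $\theta(g)=\iota(\bar g)^{-1}$, and consider
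\[X(F)=\{x\in G(E)\mid x\theta(x)=1\}.\]
Every Galois symmetric space with a quasi-split stabilizer has this form. For $E=\bF_q(\!(t)\!)$ and $F=\bF_q(\!(t^2)\!)$ this includes the rational points of the twisted loop symmetric spaces of Chen and Yi \cite{CY}. They match the simple spherical perverse sheaves on these spaces with representations of centralizers of involutions in a dual group; see also \cite{C}. Their result reflects a larger prediction of Prasad \cite{P} and of Sakellaridis--Venkatesh \cite{SV}: the spectrum of $X(F)$ should consist of the base changes of representations of $G(F)$, counted with multiplicity.

For $G=\GL_n$, Jacquet and Ye \cite{JY} proposed to prove this by comparing the Kuznetsov trace formula of $G$ with a relative trace formula for $X$. Their fundamental lemma was proved by Ng\^o \cite{N} in positive characteristic and by Jacquet \cite{J} in characteristic zero. It underlies the work of Feigon--Lapid--Offen \cite{FLO} on unitary periods and the Plancherel formula of Beuzart-Plessis \cite{BP1} for Hermitian matrices. We know of no earlier version of it outside type $A$. For other work on Prasad's conjecture see \cite{BP2,Z} and the survey \cite{BP3}, and for a categorical formulation see \cite{TL}.

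We prove the fundamental lemma for every unramified $G$. It is the identity
\[\int_{N(E)}\one_{X(\cO)}(\iota(\bar n)\dot w_0an)\,\psi_E(n)^{-1}dn
=\pm\int_{N(F)^2}\one_{G(\cO)}(n_1\dot w_0an_2)\,\psi(n_1n_2)^{-1}dn_1dn_2\]
for $E/F$ unramified and $a\in T(F)$, with an explicit sign (Theorem \ref{FL}). It holds in every positive characteristic, and for $p$-adic fields with $p$ large.

We then let $F$ have positive characteristic and allow $G$ and $E/F$ to be ramified. We impose two conditions on $G$, which can be met without changing its adjoint group. We show that the generic part of $L^2(X(F))$ is isomorphic to the generic part of $L^2(G(F))$ after passing to Whittaker coefficients, compatibly with restriction of Langlands parameters from $W_F$ to $W_E$ (Theorem \ref{Plancherel}). For semisimple $G$, it follows that the generic discrete spectrum of $X(F)$ with a given parameter has total multiplicity equal to the number of generic discrete series of $G(F)$ whose parameters restrict to it (Theorem \ref{mult}). This gives the existence of distinguished representations as well as a constraint on their parameters.

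The spectral results fall short of the full conjectures in three respects. They concern only generic representations. They need positive characteristic, where V.~Lafforgue's theorem is available. Finally, the parameters are semisimple and are compared through all representations of the $L$-group, which for some groups is coarser than conjugacy.

As in \cite{N}, the two sides of the fundamental lemma are traces of two Frobenius maps that differ by an involution, and we show by perverse continuation that this involution acts by a sign. Ng\^o's proof of perversity is an induction on $n$ through Fourier transforms on matrices. We work instead on the open zastava space, and consider the map which records the polar parts of the simple root coordinates of both unipotent variables. The new point is that this map is small (Proposition \ref{small}). It is not proper, but it is affine, and that is enough. For the spectral results we extend the local trace formulas of \cite{BP1} to general $G$ and add a global argument. Smooth transfer is not needed.

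Sections \ref{group} and \ref{orbits} introduce the Kloosterman integrals and the varieties that compute them. Section \ref{estimates} contains the dimension estimates and Section \ref{sec:FL} the fundamental lemma. Section \ref{LTF} gives the local trace formula and Section \ref{center} the global argument. The spectral results are in Section \ref{applications}.

\section{Group data}\label{group}

\subsection{Symmetric varieties}
Fix an $F$-pinning $(B=TN,\{x_i\}_{i\in I})$ of $G$, where $I$ indexes the absolute simple roots $\alpha_i$. Let $\phi_i:\SL_2\to G$ be the corresponding homomorphisms and $\chi_i:N\to\mathbb G_a$ the simple root coordinates. The sum $\chi=\sum\chi_i$ is defined over $F$, and so is the Tits representative $\dot w_0$ of the longest element. Write $\alpha_{i^*}=-w_0\alpha_i$. For $\lambda=\sum d_i\ca_i$ put $|\lambda|=\sum d_i$, and write $\lambda\geq0$ if all $d_i\geq 0$.

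Let $\iota$ be the anti-involution of $G$ with $\iota(a)=w_0(a)$ for $a\in T$ and $\iota(x_i(b))=x_{i^*}(b)$. It preserves $\chi$ and fixes $\dot w_0T$ pointwise. The anti-involution $\tau(g)=\dot w_0^{-1}\iota(g)\dot w_0$ fixes $T$ pointwise, and
$\tau(x_i(b))=\phi_i\left(\begin{smallmatrix}1&0\\-b&1\end{smallmatrix}\right)$.

For a quadratic \'etale $F$-algebra $E$ with conjugation $g\mapsto\bar g$, put
\[X=\{x\in\on{Res}_{E/F}G\mid\iota(\bar x)=x\},\qquad x\cdot g=\iota(\bar g)xg.\]
The group $G(E)$ has finitely many orbits on $X(F)$, all open. The stabilizer $H_x$ of $x$ is an $F$-form of $G_E$, and $H_1$ is the quasi-split group called $G^{\mathrm{op}}$ in \cite{P}. If $E=F\times F$, either projection identifies $X$ with $G$, and $G\times G$ acts by $x\mapsto\iota(g_1)xg_2$. Groups act on functions by $(g\Phi)(x)=\Phi(x\cdot g)$.

Fix a non-trivial character $\psi$ of $F$. We write $\psi$ also for $\psi\circ\chi$ on $N(F)$, and $\psi_E$ for $\psi\circ\tr_{E/F}\circ\chi$ on $N(E)$. The word \emph{generic} refers to these characters.

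\subsection{Loop spaces}\label{loop}
Let $G$ be over $k=\overline\bF_q$. Let $S_\mu$ and $S^-_\mu$ be the orbits of $LN$ and $LN^-$ through $t^\mu$ in $\Gr_G=LG/L^+G$. Let $P_i^\pm$ be the opposite parabolic subgroups whose common Levi subgroup $M_i$ has simple root $\alpha_i$. We use the following facts; see \cite[\S3]{MV}, \cite{BFGM}, \cite[\S5.3]{Zhu}.
\begin{itemize}
\item[(a)] The orbits are ind-affine, $\overline{S_\mu}=\bigcup_{\nu\leq\mu}S_\nu$, and $\overline{S^-_\mu}=\bigcup_{\nu\geq\mu}S^-_\nu$.
\item[(b)] $S_\mu\cap S^-_\nu$ is empty unless $\nu\leq\mu$, and is then a variety of pure dimension $|\mu-\nu|$. It lies in $\Gr_{M_i}$ if $\mu-\nu=\ca_i$.
\item[(c)] The Iwasawa decompositions for $P_i^\pm$ define $LM_i$-equivariant maps of sets $q_i^\pm:\Gr_G\to\Gr_{M_i}$. The orbits $S_\mu$ and $S_\mu^-$ are the preimages under $q_i^+$ and $q_i^-$ of the corresponding orbits for $M_i$. The map $q^-_i$ is a morphism on each locally closed subset $\bigcup_{j\in\mathbb Z}S^-_{\mu+j\ca_i}$.
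\end{itemize}

\section{Orbits and Kloosterman integrals}\label{orbits}

\subsection{The open cell}
Let $X^\circ$ be the intersection of $X$ with the open Bruhat cell, and put $x_a=\dot w_0a$. By uniqueness in the Bruhat decomposition, $(a,n)\mapsto x_a\cdot n$ is an isomorphism
\begin{equation}\label{cell}
T\times\on{Res}_{E/F}N\cong X^\circ.
\end{equation}
Fix Haar measures. Since $X$ is a form of $G$, it has an invariant volume form. We scale the resulting measure so that it equals $\delta(a)\,da\,dn$ on $X^\circ(F)$, where $\delta$ is the modulus character of $B(F)$.

For $\Phi\in C_c^\infty(X(F))$ and $a\in T(F)$ put
\[\Omega(a,\Phi)=\int_{N(E)}\Phi(x_a\cdot n)\psi_E(n)^{-1}dn.\]
Taking $E=F\times F$ defines the usual Kloosterman integral $\Omega(a,f)$ of $f\in C_c^\infty(G(F))$. For compact $C\subset T(F)$ the image of $C\times N(E)$ is closed in $X(F)$. So the integral converges and is locally constant in $a$. By \eqref{cell}, every function in $C_c^\infty(T(F))$ arises from some $\Phi$ supported in $X^\circ(F)$. If $u$ lies in a compact subgroup of $T(E)$ fixing $\Phi$, then
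\begin{equation}\label{twist}
\int_{N(E)}\Phi(x_a\cdot n)\psi_E(unu^{-1})^{-1}dn=\Omega(a(u\bar u)^{-1},\Phi).
\end{equation}

\subsection{Kloosterman varieties}
Let $F=\bF_q(\!(t)\!)$, with ring of integers $\cO$. Assume that $G$ and its pinning are defined over $\bF_q$ and that $\psi$ has conductor $\cO$. Then $\psi(x)^{-1}=\psi_0(\on{res}(\xi x\,dt))$ for a unit $\xi$ and a non-trivial character $\psi_0$ of $\bF_q$. Fix $\bC\cong\Ql$, and let $\cL$ be the Artin--Schreier sheaf with trace function $\psi_0$. For $a\in T(F)$ put
\[Y_a=\{(n_1,n_2)\in(LN/L^+N)^2\mid\tau(n_1)an_2\in L^+G\},\]
\[h(n_1,n_2)=\on{res}\big(\xi(\chi(n_1)+\chi(n_2))dt\big),\qquad s(n_1,n_2)=(n_2,n_1).\]
Applying $\tau$ shows that $s$ is an involution of $Y_a$. It preserves $h$.

Write $a=ut^\lambda$ with $u\in T(\cO)$, and call $\lambda$ the valuation of $a$. Put $Y^\lambda=Y_{t^\lambda}$ and ${}^un=unu^{-1}$. Since $\tau({}^un)=u^{-1}\tau(n)u$, we have isomorphisms
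\begin{equation}\label{Y}
Y_a\cong Y^\lambda\cong S_0\cap S^-_{-\lambda}.
\end{equation}
The first is $(n_1,n_2)\mapsto(m_1,m_2)=({}^un_1,n_2)$. The second sends $(m_1,m_2)$ to $m_2L^+G=t^{-\lambda}\tau(m_1)^{-1}L^+G$. In particular $Y_a$ is empty unless $\lambda\geq0$, and then has dimension $|\lambda|$.

\begin{lem}\label{traces}
Let $E/F$ be the unramified quadratic extension, and give $N(\cO)$ and $N(\cO_E)$ volume one. Then $\Omega(a,\one_{G(\cO)})$ and $\Omega(a,\one_{X(\cO)})$ are the traces of $\on{Fr}$ and of $s\circ\on{Fr}$ on $R\Gamma_c(Y_{a,k},h^*\cL)$.
\end{lem}
\begin{proof}
The fixed points of $\on{Fr}$ are the points of $Y_a$ with $n_1,n_2\in N(F)/N(\cO)$. Those of $s\circ\on{Fr}$ are the points $(\bar n,n)$ with $n\in N(E)/N(\cO_E)$. Apply the Grothendieck--Lefschetz formula to $Y_a$ and to its twist by $s$.
\end{proof}

\section{Dimension estimates}\label{estimates}

We work over $k$. Fix $\lambda=\sum d_i\ca_i\geq0$ and put $d=|\lambda|$. The variety $Y^\lambda$ does not change when $G$ is replaced by the simply connected cover of its derived group, so we assume that $G$ is simply connected.

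\subsection{Polar parts}
For $(m_1,m_2)\in Y^\lambda$, let $c_i$ and $b_i$ be the classes of $\chi_i(m_1)$ and $\chi_i(m_2)$ modulo $k[[t]]$. Up to sign, $t^{d_i}\chi_i(m_1)$ and $t^{d_i}\chi_i(m_2)$ are matrix coefficients of $\tau(m_1)t^\lambda m_2$ in the $i$-th fundamental representation. They are therefore integral, and we get a morphism
\[p=(c,b):Y^\lambda\to V^\lambda=\Big(\bigoplus_it^{-d_i}k[[t]]/k[[t]]\Big)^2.\]
We will use the identity
\begin{equation}\label{matrix}
\tau(x_i(c_0/t))\,t^{\ca_i}\,x_i(b_0/t)=\phi_i\begin{pmatrix}t&b_0\\-c_0&(1-b_0c_0)/t\end{pmatrix},\qquad b_0,c_0\in k.
\end{equation}
Together with \S\ref{loop}(b), it shows that $p$ identifies $Y^{\ca_i}$ with the hyperbola $b_0c_0=1$.

The next lemma is a variant of a statement in \cite[\S7]{FGV}. The use of the maps $q_i^\pm$, here and below, comes from the construction of crystals in \cite{BG}.

\begin{lem}\label{nonzero}
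If $d\geq1$, then neither $b$ nor $c$ vanishes identically on an irreducible component $C$ of $Y^\lambda$.
\end{lem}
\begin{proof}
By the symmetry $s$ it suffices to treat $c$. Let $\overline C$ be the closure of $C$ in $\Gr_G$. Its open subset $\overline C\cap S^-_{-\lambda}$ is affine of dimension $d\geq 1$, so the complement is non-empty of dimension $d-1$. The complement is covered by finitely many $S_\mu\cap S^-_\nu$ with $\mu\leq0$ and $\nu>-\lambda$. Such an intersection has dimension less than $d-1$ unless $\mu=0$ and $\nu=-\lambda+\ca_i$. Hence $\overline C$ meets $S^-_{-\lambda+\ca_i}$ for some $i$.

On $C$ we have $q_i^-=t^{-\lambda}\tau(x_i(c_i))^{-1}L^+M_i$. If $c_i$ vanished on $C$, then $q_i^-$ would equal $t^{-\lambda}$ on $C$. By continuity it would take the same value on $\overline C\cap S^-_{-\lambda+\ca_i}$, contrary to \S\ref{loop}(c).
\end{proof}

\subsection{Smallness}
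\begin{prop}\label{small}
Assume $d\geq2$.
\begin{itemize}
\item[(i)] Every irreducible component $C$ of $Y^\lambda$ satisfies $\dim p(C)\geq2$.
\item[(ii)] $\dim Y^\lambda\times_{V^\lambda}Y^\lambda\leq2d-2$.
\end{itemize}
\end{prop}
\begin{proof}
(i): Suppose $\dim p(C)\leq1$. The connected group $L^+T_\ad$ acts on $S_0\cap S^-_{-\lambda}$ and preserves $C$. An element $u$ multiplies $b_j$ by $\alpha_j(u)$ and $c_j$ by $\alpha_j(u)^{-1}$. The dimension of the orbit of $(c,b)$ is thus the sum over $j$ of the larger of the pole orders of $b_j$ and $c_j$. By Lemma \ref{nonzero} there are $i\in I$ and $\kappa\in k^\times$ such that
\[p(C)=\{c_i=c_0/t,\ \ b_i=b_0/t,\ \ b_0c_0=\kappa,\ \ b_j=c_j=0\text{ for }j\neq i\}.\]
The fibers of $C\to p(C)$ have dimension $d-1$.

The loop rotation $t\mapsto\zeta t$ of $\Gr_G$ also preserves $C$. It multiplies $b_0$ by $\zeta^{-1}$ and $c_0$ by $\zeta^{\langle\alpha_i,\lambda\rangle-1}$. Hence $\langle\alpha_i,\lambda\rangle=2$, so $\nu=\lambda-\ca_i$ is central in $M_i$.

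For any $(b_0,c_0)\in k^2$, let $Y(b_0,c_0)\subset Y^\lambda$ be the locus where $b_i=b_0/t$ and $c_i=c_0/t$. By \S\ref{loop}(c), it is the entire fiber of $(q_i^+,q_i^-):\Gr_G\to\Gr_{M_i}^2$ over the pair
\[y_+=x_i(b_0/t)L^+M_i,\qquad y_-=t^{-\lambda}\tau(x_i(c_0/t))^{-1}L^+M_i.\]
By $LM_i$-equivariance, its dimension depends only on the relative position of $y_-$ and $y_+$. This is the $L^+M_i$-double coset of $t^\nu$ times the element \eqref{matrix}.

Suppose $\kappa\neq1$. The double coset is the same for all $(b_0,c_0)$ with $b_0c_0\neq1$. Thus $\dim Y(b_0,c_0)\geq d-1$ on a two-dimensional set of pairs. This gives $\dim Y^\lambda\geq d+1$, which is false.

Suppose $\kappa=1$. When $b_0c_0=1$ the element \eqref{matrix} is integral, so $y_-=t^{-\nu}y_+$. Translate a fiber of $C\to p(C)$ by $x_i(-b_0/t)$. We obtain a variety $C'$ of dimension $d-1$ on which $q_i^+=1$ and $q_i^-=t^{-\nu}$. Hence $C'\subset S_0\cap S^-_{-\nu}=Y^\nu$. The $\chi_j$ are homomorphisms, so $b$ vanishes on $C'$. As $|\nu|=d-1\geq1$, this contradicts Lemma \ref{nonzero}.

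(ii): Stratify the image of $p$ by fiber dimension. A stratum of dimension $e$ with fibers of dimension $f$ has $e+f\leq d$, and contributes dimension $e+2f$ to the fiber product. If $e+2f\geq2d-1$, then $e+f=d$ and $e\leq1$. This is excluded by (i).
\end{proof}

\section{The fundamental lemma}\label{sec:FL}

\subsection{Zastava spaces}
Keep the notation of Section \ref{estimates}. Let $\cC$ be the affine space of tuples $(Q_i)$ of monic polynomials in $z$ with $\deg Q_i=d_i$. Put $D=\prod Q_i$ and $Q=\prod\ca_i(Q_i)$. For a point of $\cC$ over a $k$-algebra $R$, let $R_D$ be the $D$-adic completion of $R[z]$. Let $Z\to\cC$ classify pairs
\[m_1,m_2\in N(R_D[1/D])/N(R_D)\quad\text{with}\quad\tau(m_1)Qm_2\in G(R_D).\]
This is the open zastava space \cite[\S2]{BFGM}. Indeed, $m_2$ has a unique representative which is a map $\bP^1_R\setminus\{D=0\}\to N$ with value $1$ at infinity. The class $m_1$ is unique if it exists, and it exists exactly when this map extends to a map $\bP^1_R\to B^-\backslash G$ pulling the Schubert divisors back to the divisors of the $Q_i$. So $Z$ is the scheme of based maps of degree $\lambda$ to the flag variety, which is smooth of dimension $2d$. It is affine, since by definition it is closed in an ind-affine ind-scheme.

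Let $\cV\to\cC$ be the vector bundle $(\bigoplus_iQ_i^{-1}R[z]/R[z])^2$. Polar parts define an affine morphism $p=(c,b):Z\to\cV$. At a zero $x$ of $D$, write $Q=u_x(z-x)^{\lambda_x}$ with $u_x$ regular at $x$. By \eqref{Y}, the fiber of $p$ over $(Q_i)\in\cC$ is isomorphic to
\begin{equation}\label{factor}
\prod_xY^{\lambda_x}\to\prod_xV^{\lambda_x}.
\end{equation}
Let $\Delta\subset\cC$ be the locus where $D$ has a multiple zero. A subscript $\Delta$ denotes base change to $\Delta$.

\begin{lem}\label{perverse}
The complex $p_!\Ql[2d]$ lies in ${}^pD^{\geq0}(\cV)$, and its $*$-restriction to $\cV_\Delta$ lies in ${}^pD^{\leq-1}(\cV_\Delta)$.
\end{lem}
\begin{proof}
The first claim is Artin's vanishing theorem \cite[4.1.2]{BBD}. For the second, consider a stratum of $\Delta$ on which $D$ has $r$ distinct zeros. It has dimension $r$. In \eqref{factor}, a simple zero contributes $1=2|\lambda_x|-1$ to the dimension of the fiber product. A multiple zero contributes at most $2|\lambda_x|-2$ by Proposition \ref{small}, and there is at least one. Hence
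\[\dim(Z\times_\cV Z)_\Delta\leq r+\sum_x(2|\lambda_x|-1)-1=2d-1.\]
The stalk of $R^jp_!\Ql$ vanishes at points whose fiber has dimension less than $j/2$. So the support of its restriction to $\cV_\Delta$ has dimension at most $2d-1-j$.
\end{proof}

\subsection{The sign of the involution}
\begin{thm}\label{sign}
Let $G$ be any connected reductive group over $\bF_q$, and let $a\in T(F)$ have valuation $\lambda\geq0$. Then $s$ acts on $H_c^*(Y_{a,k},h^*\cL)$ by $(-1)^{|\lambda|}$.
\end{thm}
\begin{proof}
The group $T_\ad(R_D)$ acts on $Z(R)$ by $(m_1,m_2)\mapsto({}^um_1,{}^{u^{-1}}m_2)$. Since $Z$ has finite type, the action factors through the smooth group scheme $\cT=T_\ad(R[z]/D^e)$ over $\cC$ for large $e$. Put $\cB=\cT\times_\cC\cT$, with points $(u_1,u_2)$. On $Z\times_\cC\cB$ define
\[\tilde h=\sum_i\on{res}\big((\alpha_i(u_1)c_i+\alpha_i(u_2)b_i)dz\big),\qquad
\tilde s(m_1,m_2)=({}^{u_2/u_1}m_2,{}^{u_1/u_2}m_1),\]
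where $\on{res}$ is the sum of the residues at the zeros of $D$. Then $\tilde s$ is an involution over $\cB$ which preserves $\tilde h$. It is a twist of the Cartan involution studied in \cite{BDF}.

Let $\cK$ be the $!$-direct image of $\tilde h^*\cL$ to $\cB$. If $a=ut^\lambda$, take $Q_i=z^{d_i}$, $\alpha_i(u_2)=\xi$ for all $i$, and $u_1=u_2u^{-1}$. By \eqref{Y}, the fiber over this point of $\cB$ is $(Y_a,h,s)$. So it suffices to show that $\tilde s$ acts on $\cK$ by $(-1)^d$.

Over a point outside $\cB_\Delta$, the fiber is a product of $d$ hyperbolas. After rescaling coordinates, each has the form $\{yy'=\kappa\}$ with function $y+y'$, and the involution exchanges $y$ and $y'$. The invariant part of its cohomology is $H_c^*(\bA^1,\cL)=0$, so the involution acts by $-1$. By the K\"unneth formula, $\tilde s$ acts by $(-1)^d$ on the stalks outside $\cB_\Delta$.

The residue pairing identifies $\cV^*$ with $(\bigoplus_iR[z]/Q_i)^2$. The map $\cB\to\cV^*$ given by the $\alpha_i(u_1)$ and $\alpha_i(u_2)$ is an open embedding into a vector bundle followed by a linear surjection, so it is smooth. Up to shift, $\cK$ is the pullback along this map of the Fourier--Deligne transform of $p_!\Ql[2d]$. This transform is perverse exact and commutes with base change \cite[\S\S1.2--1.3]{Lau}. By Lemma \ref{perverse}, after a shift,
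\[\cK\in{}^pD^{\geq0}(\cB),\qquad \cK|_{\cB_\Delta}\in{}^pD^{\leq-1}(\cB_\Delta).\]
The direct summand of $\cK$ on which $\tilde s$ acts by $-(-1)^d$ is supported on $\cB_\Delta$. It therefore lies in both ${}^pD^{\geq0}$ and ${}^pD^{\leq-1}$, and is zero.
\end{proof}

\subsection{Kloosterman identities}
\begin{thm}\label{FL}
Let $G$ be a pinned reductive group over the ring of integers $\cO$ of $F$. Let $E/F$ be the unramified quadratic extension, let $\psi$ have conductor $\cO$, and give $N(\cO)$ and $N(\cO_E)$ volume one. Assume that $F$ has positive characteristic, or that its residue characteristic exceeds a bound depending only on the root datum of $G$ with its Frobenius action. Then, for $a\in T(F)$ of valuation $\lambda$,
\[\Omega(a,\one_{X(\cO)})=(-1)^{|\lambda|}\,\Omega(a,\one_{G(\cO)})\]
if $\lambda\geq0$, and both integrals vanish otherwise.
\end{thm}
\begin{proof}
In positive characteristic, combine Lemma \ref{traces} and Theorem \ref{sign}. In general both sides are motivic exponential integrals. Their parameters are $a$, a scalar rescaling the additive character, and polynomials defining the unramified extensions involved, as in \cite{CHL}. By the transfer principle \cite[\S9]{CL}, for large residue characteristic the validity of such an identity for all parameters and additive characters depends only on the residue field.
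\end{proof}

\section{A local trace formula}\label{LTF}

From now on we assume:
\begin{itemize}
\item[(H1)] the center of $G$ is smooth;
\item[(H2)] there is an $F$-rational character $\rho$ of $T$ with $\langle\rho,\ca_i\rangle=1$ for all $i$.
\end{itemize}
Both hold for $\GL_n$, and for simply connected groups whose center has order invertible in $F$. For any adjoint group they hold for $(G_{sc}\times T_{sc})/Z(G_{sc})$.

In this section $E$ may be split. Put $\bG=G(E)$ and $\bN=N(E)$, and let $\bN'\subset\bN$ be the common kernel of the $\chi_i$. Then $\bN/\bN'$ is a product of local fields $E_j$, on which $T_\ad(E)=\prod E_j^\times$ acts by multiplication. Let $\Xi$ be the Harish-Chandra function of $\bG$. Versions of the next two lemmas in characteristic zero are known; see in particular \cite[\S6.3]{SV} and \cite[\S2]{LM}. We include proofs valid in any characteristic.

\subsection{Convergence}
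\begin{lem}\label{conv}
(i) The integral $\int_{\bN'}\Xi(nn')dn'$ is a bounded function of $n\in\bN$.

(ii) The representation $L^2(X(F))$ of $\bG$ is tempered.
\end{lem}
\begin{proof}
(i): We may assume that $G$ is adjoint. Let $\delta_E$ be the modulus character of $B(E)$. Put $f_s(bk)=\delta_E(b)^{(1+s)/2}$ for $k$ in a special maximal compact subgroup, and $A_s(n)=\int_{\bN'}f_s(\dot w_0nn')dn'$. Up to a constant, $\Xi(g)=\int_\bN f_0(\dot w_0ng)f_0(\dot w_0n)dn$. So it suffices to show that $A_0\in L^2(\bN/\bN')$.

For $\on{Re}s>0$ the function $A_s$ is integrable, and its Fourier transform is supported in a compact set independent of $s$. Its value at $\psi_E\circ\Ad(u)$, for $u\in T(E)$, is
\[\widehat A_s(u)=\delta_E(u)^{(s-1)/2}W_s(u),\]
where $W_s$ is the Jacquet integral of $f_s$. By \cite[\S\S1--2]{CS}, $W_s(u)$ is a Laurent polynomial in $q^{s/2}$, and uniqueness of Whittaker functionals gives $W_{-s}=\gamma(s)W_s$ with $\gamma$ rational in $q^{s/2}$.

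Choose a small $\epsilon>0$ such that $\gamma$ has no pole on $\on{Re}s=\epsilon$. Then $\widehat A_s(u)=O(1)$ on that line, and $\widehat A_s(u)=O(\delta_E(u)^{-\epsilon})$ on $\on{Re}s=-\epsilon$. By the maximum principle, $\widehat A_s(u)=O(1+\delta_E(u)^{-\epsilon})$ uniformly for $0<s\leq\epsilon$. As $\delta_E$ is a monomial in the $|u_j|$, this bound is locally square integrable on $\prod E_j$ when $\epsilon$ is small. Plancherel's theorem and Fatou's lemma give the claim.

(ii): For $K\subset\bG$ compact open, the matrix coefficient of $\one_{xK}$ is a constant times $\vol(H_x(F)\cap KgK)/\vol(KgK)$. As a representation of $H_x$, the Lie algebra of $\bG$ is two copies of that of $H_x$. The Cartan decompositions of the two groups therefore bound this coefficient by $O(\vol(KgK)^{-1/2})=O(\Xi(g))$. This implies temperedness \cite{CHH}.
\end{proof}

\subsection{Whittaker forms}
Let $\bN_m\subset\bN$ be the preimage of $\prod\mathfrak p_j^{-m}$, where $\mathfrak p_j$ is the maximal ideal of $E_j$. Let $v,v'$ be vectors in a tempered unitary representation, fixed by a compact open subgroup $K$. By \cite{CHH}, $|\langle gv,v'\rangle|\leq C_K\Xi(g)\|v\|\|v'\|$. So the integral
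\[(v,v')_\psi=\int_{\bN_m}\langle nv,v'\rangle\psi_E(n)^{-1}dn\]
converges absolutely. By (H1), $T(E)\cap K$ has open image in $\prod E_j^\times$. Averaging over it shows that the integral is independent of $m\geq m(K)$, and we take $m$ in this range. The form is then $(\bN,\psi_E)$-equivariant in each variable and bounded on $K$-fixed vectors, and it commutes with direct integrals. It is positive semidefinite, since $\bN_m$ is a union of compact open subgroups.

\begin{lem}\label{generic}
If $\Pi$ is irreducible and tempered, then $(v,v')_\psi=\ell_\Pi(v)\overline{\ell_\Pi(v')}$ for a Whittaker functional $\ell_\Pi$. It is non-zero if and only if $\Pi$ is generic.
\end{lem}
\begin{proof}
By uniqueness of Whittaker functionals, we need only show that the form is non-zero for generic $\Pi$. We follow \cite[\S2]{LM}. For a supercuspidal representation $\sigma$, the matrix coefficients form a direct summand of the space of functions with the given central character and compact support modulo the center. Hence integration over the unipotent subgroup pairs the twisted coinvariants of $\sigma$ and $\sigma^\vee$ perfectly.

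In general, embed $\Pi$ in a parabolic induction $\on{Ind}\sigma$ with $\sigma$ supercuspidal. Take $v\in\Pi$ and $v^\vee\in\on{Ind}\sigma^\vee$ with non-zero images in the twisted coinvariants of $\Pi$ and $\Pi^\vee$. After averaging against the characters over a large compact subgroup of $\bN$, both are supported in the open cell \cite[\S2]{CS}. Their matrix coefficient then has compact support on $\bN$, and its integral is the pairing for $\sigma$ of their Jacquet integrals. These are non-zero in the twisted coinvariants by \cite[\S1]{CS}.
\end{proof}

Write the Plancherel decomposition as
\[L^2(X(F))=\int^\oplus\Pi\,\widehat\otimes\,M(\Pi)\,d\mu_X(\Pi),\]
where $M(\Pi)$ is the multiplicity space. Let $\Temp_\psi$ denote the generic tempered dual, and put
\[\mathscr H_X=\int^\oplus_{\Temp_\psi(G(E))}M(\Pi)\,d\mu_X(\Pi).\]
For $E=F\times F$ this is $\mathscr H_G=L^2(\Temp_\psi(G(F)),\mu_G)$, where $\mu_G$ is the Plancherel measure.

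\begin{prop}\label{isometry}
There is a unitary isomorphism $\mathscr H_X\cong L^2(T(F),\delta\,da)$ which, for every $\Phi\in C_c^\infty(X(F))$, sends the section $\Pi\mapsto(\ell_\Pi\otimes1)\Phi_\Pi$ to $\Omega(\cdot,\Phi)$.
\end{prop}
\begin{proof}
By Lemma \ref{generic}, the section has squared norm $(\Phi,\Phi)_\psi$. We compute this number in the coordinates \eqref{cell}. Lemma \ref{conv}, applied to $|\Phi|$, allows us to change the order of integration. Put $\Phi_a(n)=\int_{\bN'}\Phi(x_a\cdot nn')dn'$, a test function on $\bN/\bN'$. Fourier inversion on $\bN/\bN'$ shows that $(\Phi,\Phi)_\psi$ is the average of
\[\int_{T(F)}|\widehat\Phi_a(\psi')|^2\delta(a)\,da\]
over the characters $\psi'$ which agree with $\psi_E$ on $\bN_m$. For large $m$, each of them is $\psi_E\circ\Ad(u)$ with $u$ in a compact subgroup of $T(E)$ fixing $\Phi$. By \eqref{twist} the integral does not depend on $\psi'$. Therefore
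\[(\Phi,\Phi)_\psi=\int_{T(F)}|\Omega(a,\Phi)|^2\delta(a)\,da.\]

It remains to check density on both sides. The $\Omega(\cdot,\Phi)$ include $C_c^\infty(T(F))$. On the other side, the map to $\mathscr H_X$ extends continuously to each $L^2(X(F))^K$. A section orthogonal to its image vanishes at almost every $\Pi$ with $\ell_\Pi|_{\Pi^K}\neq0$. Letting $K$ shrink and using Lemma \ref{generic}, the section is zero.
\end{proof}

\section{Matching and the Bernstein center}\label{center}

From now on $F$ has positive characteristic and $E$ is a field. No condition on ramification is imposed. Let $\eta$ be the quadratic character of $E/F$. We say that $f\in C_c^\infty(G(F))$ and $\Phi\in C_c^\infty(X(F))$ \emph{match} if
\[\Omega(a,\Phi)=\eta(\rho(a))\,\Omega(a,f)\qquad\text{for all }a\in T(F).\]
Theorem \ref{FL} says that $\one_{G(\cO)}$ and $\one_{X(\cO)}$ match in the unramified case.

\subsection{Langlands parameters}\label{param}
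We use the following results \cite{Laf,GL,FS,LH}. An irreducible smooth representation $\pi$ of $G(F)$ has a semisimple parameter $\varphi_\pi:W_F\to{}^LG$, compatible with parabolic induction, unramified twists and the Satake isomorphism. For $\gamma\in W_F$, a $\check G$-invariant regular function of $\varphi_\pi(\gamma)$ is given by an element of the Bernstein center. Over a global function field, a cuspidal representation $\pi$ with central character of finite order admits a continuous $\ell$-adic parameter whose restriction to each local Weil group has semisimplification $\varphi_{\pi_w}$.

Let $L/F$ be a finite Galois extension which contains $E$ and splits $G$. For an algebraic representation $r$ of $\check G\rtimes\on{Gal}(L/E)$ and $\gamma\in W_E$, the functions
\[\Pi\mapsto\tr r(\varphi_\Pi(\gamma)),\qquad\pi\mapsto\tr r(\varphi_\pi(\gamma))\]
lie in the Bernstein centers of $G(E)$ and $G(F)$. We denote both by $z_{r,\gamma}$. Let $\cZ$ be the polynomial algebra on these symbols, with $\gamma$ in a countable dense subgroup of $W_E$. It acts on $C_c^\infty(X(F))$, and on $C_c^\infty(G(F))$ through right translation.

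A semisimple parameter $\varphi$ of $W_E$ defines a point $[\varphi]$ of $\Hom(\cZ,\bC)\subset\bC^{\mathbb N}$. We have $[\varphi]=[\varphi']$ if and only if $r\circ\varphi\cong r\circ\varphi'$ for all $r$.

\subsection{A global comparison}
\begin{thm}\label{compat}
If $f$ and $\Phi$ match, then $zf$ and $z\Phi$ match for every $z\in\cZ$.
\end{thm}
\begin{proof}
We may take $z=z_{r,\gamma}$. Suppose that the locally constant function
\[R(a)=\Omega(a,z\Phi)-\eta(\rho(a))\Omega(a,zf)\]
is not zero.

\emph{Step 1: global fields.} By Krasner's lemma there are a Galois extension $\dot L/\dot F$ of global fields and a place $v$ with $\dot F_v=F$ and $\dot L\otimes_{\dot F}F=L$. Then $G$, its pinning, $\rho$, $E$ and $X$ descend to $\dot F$. Write $\dot E$ for the quadratic extension and $\bA$ for the ad\`eles of $\dot F$. By Hensel's lemma, after replacing $\dot F$ by a finite separable extension inside $F$, there is $a_0\in T(\dot F)$ with $R(a_0)\neq0$.

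Choose a character of $\bA/\dot F$ whose component at $v$ is $x\mapsto\psi(cx)$ with $c$ close to $1$. By (H1), the corresponding character of $N(F)$ is $\psi\circ\Ad(u)$ with $u\in T(F)$ close to $1$. By \eqref{twist}, changing to this character replaces $a$ by $au^{-2}$ in the integrals of $f$, $\Phi$, $zf$ and $z\Phi$. So we may assume $c=1$.

\emph{Step 2: test functions.} Put $f_v=f$ and $\Phi_v=\Phi$. At places $w$ split in $\dot E$, we identify $X$ with $G$ and take $\Phi_w=f_w$.

Choose a place $v_1$ with large residue field which splits completely in $\dot L$. The group $G(\dot F_{v_1})$ has a generic supercuspidal representation: take one of depth zero attached to a character in general position of a Coxeter torus, and conjugate it by $T_\ad$. By Proposition \ref{isometry}, there is $f_{v_1}$ in its Bernstein component with $\Omega(\cdot,f_{v_1})\neq0$. The split torus $T_{\dot L}$ satisfies weak approximation. Multiplying $a_0$ by a norm from $T(\dot L)$ which is close to $1$ at $v$, we may thus assume $\Omega(a_0,f_{v_1})\neq0$.

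Choose another place $v_2$ split in $\dot E$. Let $\Lambda$ be a subgroup of finite index in the group of values at a fixed uniformizer of $v_2$ of the $\dot F$-rational central cocharacters of $G$. Let $U\subset T(\dot F_{v_2})$ be a compact open subgroup. Using \eqref{cell}, choose a $\Lambda$-invariant function $f_{v_2}$, supported in the open cell and compactly modulo $\Lambda$, with $\Omega(\cdot,f_{v_2})=\one_{a_0U\Lambda}$.

Let $S\supset\{v,v_1,v_2\}$ be a finite set of places outside which all data are unramified and $a_0\in T(\cO_w)$. At the remaining places of $S$, choose matching functions supported in the open cells, with non-zero integrals at $a_0$. Outside $S$, take the characteristic functions of the integral points. They match by Theorem \ref{FL}, and their integrals at $a_0$ equal $1$. Put $\dot f=\otimes f_w$ and $\dot\Phi=\otimes\Phi_w$.

\emph{Step 3: geometric expansions.} Write $[N]=N(\dot F)\backslash N(\bA)$ and use product measures. Put
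\[P_{\dot f}(g)=\int_{[N]}\sum_{x\in G(\dot F)}\dot f(\iota(n)xg)\psi(n)^{-1}dn,\qquad
\Theta_{\dot\Phi}(g)=\sum_{x\in X(\dot F)}\dot\Phi(x\cdot g).\]
These are automorphic functions for $G$ and for $G_{\dot E}$. The sums are locally finite, since the product formula for rational characters of $G$ bounds the elements of $\Lambda$ which contribute. Let $J(\dot f)$ and $I(\dot\Phi)$ be their Whittaker coefficients at $1$. By the support condition at $v_2$ and \eqref{cell},
\[J(\dot f)=\sum_{a\in T(\dot F)}\prod_w\Omega(a,f_w),\qquad
I(\dot\Phi)=\sum_{a\in T(\dot F)}\prod_w\Omega(a,\Phi_w),\]
and both sums are finite. We have $\prod_w\eta_w(\rho(a))=1$. So $J=I$ for any pair of functions which match at all places and have the given component at $v_2$.

\emph{Step 4: replacing $z$ by Hecke operators.} By the choice at $v_1$, both $P_{\dot f}$ and $\Theta_{\dot\Phi}$ are cuspidal. Both are invariant under $\Lambda$, and $\Theta_{\dot\Phi}$ is also invariant under central elements of norm one. Each is therefore invariant under a cocompact subgroup of the ad\`elic center. So each is a finite sum of vectors in irreducible cuspidal representations with central characters of finite order, fixed by the integral points outside $S$. Let $\sigma_1,\dots,\sigma_m$ be global parameters of all these representations, restricted to $\dot E$.

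The operator $z$ acts on the $j$-th representation by $\tr r(\sigma_j(\gamma))$. Let $w'$ be a place of $\dot E$ over a split place $w\notin S$. The group $G(\dot E_{w'})=G(\dot F_w)$ has a spherical Hecke operator $h_{w'}$ which acts on the $j$-th vector by $\tr r(\sigma_j(\on{Fr}_{w'}))$. These places of $\dot E$ have density one. By Chebotarev's theorem, $(\tr r(\sigma_j(\gamma)))_j$ lies in the $\ell$-adic closure of the set of vectors $(\tr r(\sigma_j(\on{Fr}_{w'})))_j$, and hence in their linear span. So there is one finite linear combination $h$ of the $h_{w'}$ with
\[zP_{\dot f}=hP_{\dot f}\qquad\text{and}\qquad z\Theta_{\dot\Phi}=h\Theta_{\dot\Phi}.\]
The functions $h_{w'}f_w$ and $h_{w'}\Phi_w$ coincide when $X$ is identified with $G$ through $w'$. Step 3 now gives
\[J(z\dot f)=J(h\dot f)=I(h\dot\Phi)=I(z\dot\Phi).\]

\emph{Step 5: conclusion.} The last identity says that
\[\sum_{a\in T(\dot F)}R(a)\prod_{w\neq v}\Omega(a,\Phi_w)=0\]
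for all $U$ and $\Lambda$. The sum is finite and its term at $a_0$ is not zero. The groups $U\Lambda$ have trivial intersection, so shrinking them removes all other terms. This is a contradiction.
\end{proof}

\section{Applications}\label{applications}

We keep the assumptions of Section \ref{center}, including (H1) and (H2).

\subsection{Spherical Hecke algebras}
\begin{cor}
In the unramified setting of Theorem \ref{FL}, let $b$ be the base change homomorphism from the spherical Hecke algebra of $G(E)$ to that of $G(F)$. Then $b(h)\cdot\one_{G(\cO)}$ and $h\cdot\one_{X(\cO)}$ match for every $h$.
\end{cor}
\begin{proof}
Let $\gamma\in W_E$ be a Frobenius element. The $z_{r,\gamma}$ act on spherical vectors for $G(E)$ by elements $h$ which span the Hecke algebra, and on spherical vectors for $G(F)$ by the corresponding $b(h)$. Apply Theorems \ref{FL} and \ref{compat}.
\end{proof}

\subsection{The generic Plancherel formula}
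\begin{thm}\label{Plancherel}
There is a unitary isomorphism
\[\int^\oplus_{\Temp_\psi(G(E))}M(\Pi)\,d\mu_X(\Pi)\ \cong\ L^2\big(\Temp_\psi(G(F)),\mu_G\big)\]
which, for every bounded Borel function $\beta$ on $\Hom(\cZ,\bC)$, takes multiplication by $\beta([\varphi_\Pi])$ to multiplication by $\beta([\varphi_\pi|_{W_E}])$.
\end{thm}
\begin{proof}
Identify both spaces with $L^2(T(F),\delta\,da)$ by Proposition \ref{isometry}, multiplying by $\eta\circ\rho$ on the side of $G$. This space then carries two projection-valued measures on $\Hom(\cZ,\bC)$, and we must show that they agree.

Let $\phi\in C_c^\infty(T(F))$. It is the image of a matching pair $f,\Phi$ supported in the open cells. Let $\nu_G$ and $\nu_X$ be the two scalar spectral measures of $\phi$. They have compact support: $f$ and $\Phi$ are fixed by compact open subgroups, and each $z$ is bounded on the unitary representations with vectors of a given level. By Theorem \ref{compat},
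\[\int z\overline{z'}\,d\nu_G=\int_{T(F)}\Omega(a,zf)\overline{\Omega(a,z'f)}\,\delta(a)\,da=\int z\overline{z'}\,d\nu_X\]
for all $z,z'\in\cZ$. The Stone--Weierstrass theorem gives $\nu_G=\nu_X$. Since the $\phi$ form a dense subspace, the projection-valued measures agree.
\end{proof}

\subsection{Multiplicities}
Put $m(\Pi)=\dim\Hom_{G(E)}(\Pi,L^2(X(F)))$. Dimensions and cardinalities below are taken in $\mathbb N\cup\{\infty\}$.

\begin{thm}\label{mult}
Assume in addition that $G$ is semisimple, and let $\varphi$ be a semisimple parameter of $W_E$. Let $n(\varphi)$ be the number of generic discrete series representations $\pi$ of $G(F)$ with $[\varphi_\pi|_{W_E}]=[\varphi]$.
\begin{itemize}
\item[(i)] The sum of the $m(\Pi)$ over the generic tempered $\Pi$ with $[\varphi_\Pi]=[\varphi]$ equals $n(\varphi)$.
\item[(ii)] For every generic discrete series $\pi$ of $G(F)$, there is a generic $\Pi$ which occurs discretely in $L^2(X(F))$ and satisfies $[\varphi_\Pi]=[\varphi_\pi|_{W_E}]$. Conversely, every generic $\Pi$ which occurs discretely is related in this way to some $\pi$.
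\item[(iii)] If no parameter in the class $[\varphi]$ factors through a proper Levi subgroup of the $L$-group, then
\[\sum_{\substack{\Pi\text{ generic}\\ [\varphi_\Pi]=[\varphi]}}\ \sum_{x\in X(F)/G(E)}\dim\Hom_{H_x(F)}(\Pi,\bC)=n(\varphi).\]
\end{itemize}
\end{thm}
\begin{proof}
(i): The maps $\Pi\mapsto[\varphi_\Pi]$ and $\pi\mapsto[\varphi_\pi|_{W_E}]$ have countable fibers. Indeed, there are countably many Bernstein components. On each, the conjugacy class of the value of the parameter at a power of Frobenius determines the unramified twist of the cuspidal support up to finitely many choices. So only atoms of $\mu_X$ and $\mu_G$ contribute to the fibers over $[\varphi]$. Apply Theorem \ref{Plancherel} to the characteristic function of $[\varphi]$ and compare the ranks of the two projections.

(ii): This follows from (i).

(iii): By compatibility with parabolic induction, every $\Pi$ in the sum is supercuspidal. Its isotypic part in $C_c^\infty(X(F))$ is then a semisimple direct summand, dense in its isotypic part in $L^2(X(F))$. Frobenius reciprocity identifies $m(\Pi)$ with the inner sum.
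\end{proof}

\begin{rem}
The character $\psi_E$ is trivial on $N(E)\cap H_1(F)$, as required in \cite{P}. Part (iii) is Prasad's formula for generic representations, summed over the class $[\varphi]$. The extensions of the parameter to $W_F$ are replaced in it by the generic representations of $G(F)$ that they are expected to classify.
\end{rem}

\begin{exam}
Let $G=G_2$, in any positive characteristic. Then $X(F)=G_2(F)\backslash G_2(E)$, and $[\varphi]$ determines the conjugacy class of $\varphi$ \cite{Lar}. For every separable quadratic extension $E/F$, the generic discrete spectrum of $G_2(F)\backslash G_2(E)$ with parameter $\varphi$ thus has total multiplicity equal to the number of generic discrete series of $G_2(F)$ whose parameter restricts to $\varphi$. For $q$ odd, $E=\bF_q(\!(t)\!)$ and $F=\bF_q(\!(t^2)\!)$, this space is the set of rational points of the loop symmetric space of \cite{CY} for $G_2$ and $\theta_0=\on{id}$.
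\end{exam}

\end{document}
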